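\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Example}[equation]{Example}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathfrak M}
\newcommand{\bM}{\mathbf M}
\newcommand{\bC}{\mathbf C}
\newcommand{\bS}{\mathbf S}
\newcommand{\bk}{\mathbf k}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Stab}{\operatorname{Stab}}
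\newcommand{\Attr}{\operatorname{Attr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vin}{\operatorname{in}}
\newcommand{\vout}{\operatorname{out}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Quiver varieties and Baxter algebras]
{Quiver varieties and the spectrum of Baxter algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, for every quiver, the conjecture of Maulik and Okounkov that
the equivariant quantum cohomology of a quiver variety is a Baxter
algebra of the Yangian, and we show that this algebra has simple
spectrum. As an application, the quantum product is rational and
invariant under flops. An example of type $E_8$ shows that divisors need
not generate the ring.
\end{abstract}

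\maketitle

\section*{Introduction}

Let $X$ be a nonsingular quiver variety \cite{Na94,Na98} attached to an
arbitrary finite graph, and let $T$ be a torus of symmetries of $X$
containing the dilations. Two commutative algebras act on $H^*_T(X)$,
both depending on variables $z=(z_k)$ indexed by the vertices. The first
consists of the operators of quantum multiplication, and is defined by
counting rational curves in $X$. The second is the {\it Baxter algebra}.
It is generated by the transfer matrices of a spin chain whose space of
states is $H^*_T(X)$. We show that the two algebras are equal and have
simple spectrum.

The spin chain has its origin in representation theory. Nakajima
\cite{Na01} realized the standard modules of quantum loop algebras on
equivariant $K$-groups of quiver varieties, the spectral parameters being
equivariant parameters. Varagnolo \cite{Va} did the same for Yangians and
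cohomology. Nekrasov and Shatashvili \cite{NS} predicted that the
commuting Hamiltonians on these modules are operators of quantum
multiplication. Maulik and Okounkov constructed $R$-matrices for every
graph, and stated the equality of the two algebras as a conjecture
\cite[Chapter~1]{MO}. They proved that quantum multiplication by a
tautological divisor belongs to the Baxter algebra. They also asked
whether the divisors have simple joint spectrum, or equivalently generate
the quantum cohomology. This would imply the conjecture.

To our knowledge, the conjecture has been established only in cases where
divisors do generate, such as cotangent bundles of partial flag varieties
\cite{GRTV} and moduli of framed sheaves on the plane \cite{OP,MO}.
Semisimplicity of quantum cohomology is automatic when $T$ has isolated
fixed points, but this condition fails already for the resolved $D_4$
singularity. There is a parallel theory in which stable maps are replaced
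by quasimaps. Its relation to the Bethe ansatz is developed in
\cite{PSZ,AO}, and a recent application is \cite{DKK}.

Our method has points in common with \cite{Na01}. There the commuting operators are
given by tautological bundles, tensor products are seen on torus fixed
points, and the simplicity of a module is read from the intersection
pairing and the topology of the map $\pi$ from $X$ to its affine model.
We study the {\it sign\/} of the same pairing. Since $\pi$ is semismall
and the cohomology of $X$ is algebraic, the sign is governed by the
Hodge--Riemann relations. This makes the $R$-matrices of every graph
unitary for a positive definite form.

The paper is arranged as follows. In \S\S\ref{sec:quiver}--\ref{sec:QH}
we state the known results that we use. Besides Nakajima's theory, they
are the theorem of McGerty and Nevins \cite{MN} that tautological classes
generate $H^*(X)$, and the theorem of \cite{MO} which expresses Seidel
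operators through $R$-matrices.

In \S\ref{sec:conv} we define an involution $\sigma$ of
$H^*_{\C^*}(X)$ by specializing the transposition of matrices from a
deformation of $X$. In \S\ref{sec:pos} we prove that
\[
   \langle x,y\rangle=\int_X x\cdot\sigma(y)
\]
is positive definite on the middle degree. For graphs of type $ADE$, the
transposition was used by Lusztig \cite{Lu} and Varagnolo--Vasserot
\cite{VV} to define a form on $K$-groups. Their construction needs the
longest element of the Weyl group, and ours does not. The passage to a
projective quotient, by which we bring in Hodge theory, is also used in
\cite{HRV,Wi}.

In \S\ref{sec:framing} we embed $X$ in a larger quiver variety by adding
framings, and send the new equivariant parameters to infinity. A similar
device was used for quasimaps by Smirnov \cite{Sm}. For us its purpose is
to supply enough Seidel operators to take the place of the divisors.

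In \S\ref{sec:main} we prove the main results. For every graph and all
dimension vectors:
\begin{enumerate}
\item The Baxter algebra is the algebra of quantum multiplications
(Theorem~\ref{thm:Baxter}).
\item The structure constants of the quantum product are rational in $z$,
and the ring does not depend on the stability condition
(Theorem~\ref{thm:rational}).
\item The ring is semisimple, so the transfer matrices have simple joint
spectrum. This holds even if $T$ consists of the dilations alone
(Theorem~\ref{thm:simple}).
\end{enumerate}
The principle that a cyclic vector and a hermitian form together give a
simple spectrum is due, for Gaudin models, to
Mukhin--Tarasov--Varchenko \cite{MTV} and Feigin--Frenkel--Rybnikov
\cite{FFR}.

In \S\ref{sec:E8} we answer the question of Maulik and Okounkov in the
negative. A six dimensional quiver variety of type $E_8$ has an
automorphism which fixes all divisor classes and acts nontrivially on
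$H^4$. So divisors alone could not have proved the conjecture. The
example is suggested by the reducibility of the Casimir connection on
certain zero weight spaces, found by Millson and Toledano Laredo
\cite{MTL}.

We do not locate the poles of the quantum product, and we do not match
the eigenvalues with solutions of the Bethe equations.

\tableofcontents

\section{Quiver variety}\label{sec:quiver}

Cohomology has complex coefficients unless we say otherwise. Homology
means Borel--Moore homology.

\subsection{Notation}
Fix a finite graph with vertex set $I$. Multiple edges and edge loops are
allowed. Let $E$ be the set of oriented edges, $h\mapsto\overline h$ the
reversal, and $\Omega\subset E$ an orientation. Let $\bC$ be the Cartan
matrix, in which each loop lowers a diagonal entry by $2$. For $I$-graded
spaces $V$, $W$ of dimensions $\bv$, $\bw$, the symbol $\Hom(W,V)$ means
graded maps. Put
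\begin{gather*}
  \bM=\bigoplus_{h\in E}\Hom(V_{\vout(h)},V_{\vin(h)})
      \oplus\Hom(W,V)\oplus\Hom(V,W),\\
  \mu(B,i,j)_k=\sum_{\vin(h)=k}\pm B_hB_{\overline h}+i_kj_k,
\end{gather*}
where the sign is $+$ exactly for $h\in\Omega$. Let
$G_\bv=\prod_k\mathrm{GL}(V_k)$.

We take a stability parameter $\theta\in\R^I$ whose entries are linearly
independent over $\Q$. Any generic parameter can be moved to such a one
without changing the variety. Set
\[
  X=\M_\theta(\bv,\bw)=\mu^{-1}(0)^{\theta\text{-st}}/G_\bv,\qquad
  \M_0=\mu^{-1}(0)/\!\!/G_\bv,
\]
and let $\pi\colon X\to\M_0$ be the natural projective morphism. If $X$
is nonempty, it is a symplectic manifold of dimension $2d$, where
\begin{equation}\label{eq:dim}
   d=\bv\cdot\bw-\tfrac12\,\bv\cdot\bC\bv .
\end{equation}
The tautological bundles are again denoted by $V_k$. We normalize
$\theta$ so that $\sum\theta_kc_1(V_k)$ is ample. We call $\theta$
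{\it positive\/} if all $\theta_k>0$. Stability then means that the image
of $i$ generates $V$ under $B$.

Replacing the equation $\mu=0$ by $\mu=s\cdot\mathrm{id}$, we get a
smooth family $\widetilde X\to\C$ with fibers $X_s$, where $X_0=X$. Let
$s\ne0$. Then no nonzero $B$-invariant graded subspace lies in
$\operatorname{Ker}j$, and no proper one contains $\operatorname{Im}i$,
as one sees by taking the trace of $\mu$ on the subspace or on the
quotient. Hence $X_s$ is affine and independent of $\theta$.

\subsection{Torus action}
Let $\C^*$ act on $\bM$ with weight one. Let $T_0$ be a torus, possibly
trivial, which acts on $W$ and rescales $B_h$ and $B_{\overline h}$ by
inverse characters. Put
\[
   T=\C^*\times T_0,\qquad \bS=H^*_T(\mathrm{pt}),\qquad
   \bk=\operatorname{Frac}\bS,\qquad H(X)=H^*_T(X)\otimes_\bS\bk .
\]
Let $t\in\bS$ be the weight one character of $\C^*$. The parameter
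$\hbar$ of \cite{MO} is $2t$ up to sign. For maximal $T_0$ we recover the
torus of \cite{MO} up to isogeny. Since $\C^*$ contracts $\M_0$ to the
origin, its fixed point set in $X$ is compact. So localization defines
$\int_X\colon H(X)\to\bk$, and the resulting pairing is perfect.

\begin{Proposition}\label{prop:known}
\textup{(1)} The map $\pi$ is semismall onto its image. In particular
$\dim\pi^{-1}(0)\le d$. Moreover $X$ is homotopy equivalent to
$\pi^{-1}(0)$.

\textup{(2)} The ring $H^*(X)$ is generated by the Chern classes of the
$V_k$. Hence $X$ is connected, and $H^*_T(X)$ is free over $\bS$ and is
generated by the equivariant Chern classes.

\textup{(3)} The restriction $H^*(\widetilde X)\to H^*(X_s)$ is bijective
for every $s$.
\end{Proposition}

\begin{proof}
For (1) see \cite[10.11]{Na98}, \cite[\S2]{Na09} and \cite[\S1]{HRV}.
Statement (2) is the main theorem of \cite{MN}; that the cohomology is
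algebraic goes back to \cite[\S7]{Na01}. For (3) see \cite[\S1.3]{HRV}.
\end{proof}

\subsection{Fixed point subvarieties}\label{subsec:fixed}
Suppose that $W=W^0\oplus\dots\oplus W^N$ as a $T_0$-module. Let the
torus $A=(\C^*)^{N+1}$ scale the summands, with equivariant parameters
$u_0,\dots,u_N$. Then
\[
   X^A=\bigsqcup_{\bv^0+\dots+\bv^N=\bv}\ \prod_a\M_\theta(\bv^a,\bw^a),
\]
and likewise for $X_s$ (see \cite[\S2.4]{MO}). Each component $Z$ is a
quiver variety for a disjoint union of copies of our graph. We write
$\dim Z=2d_Z$ and $c_Z=d-d_Z$, and denote the normal bundle by $N_Z$.

The direct sum map $\prod_a\M_0(\bv^a,\bw^a)\to\M_0$ has finite fibers,
so $Z\to\M_0$ is semismall onto its image. Therefore
\begin{equation}\label{eq:Steinberg}
   \dim Z\times_{\M_0}Z'\le d_Z+d_{Z'} .
\end{equation}
This remains true if $Z$ and $Z'$ belong to different $\theta$, or if one
of the two maps is composed with an automorphism of $\M_0$.

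\section{Baxter algebra}\label{sec:Baxter}

\subsection{Stable envelopes}
An ordering $o$ of $\{0,\dots,N\}$ determines the chamber of cocharacters
of $A$ for which $\Hom(W^b,W^a)$ is attracting whenever $a$ precedes $b$.
Let $\overline o$ be the reverse ordering. We use the polarization
\[
  T^{1/2}=\sum_{h\in\Omega}\Hom(V_{\vout(h)},V_{\vin(h)})
     +\Hom(W,V)-\Hom(V,V).
\]
Let $e_Z\in H^*_A(\mathrm{pt})$ be the product of the nonzero $A$-weights
of $T^{1/2}|_Z$, taken with their multiplicities. It has degree $c_Z$,
and is equal to a sign $\sgn^o_Z$ times the product of the repelling
weights of $N_Z$. Thus
\begin{equation}\label{eq:sign}
   \sgn_Z^{\overline o}=(-1)^{c_Z}\sgn^o_Z .
\end{equation}
For $s\neq0$ let $\Attr_o(Z_s)\subset X_s\times Z_s$ be the set of pairs
$(x,y)$ such that $x$ flows to $y$. The {\it specialization\/} of a
family of cycles defined for $s\ne0$ is the intersection of its closure
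with the divisor $s=0$.

\begin{Proposition}\label{prop:Stab}
The specialization of $\sum_Z\sgn^o_Z[\Attr_o(Z_s)]$ defines a map
\[
   \Stab_o\colon H^*_{T\times A}(X^A)\to H^*_{T\times A}(X)
\]
with the following properties.

\textup{(1)} For $\alpha\in H^*_T(X^A)$, the class
$\Stab_o(\alpha)|_Z-e_Z\,\alpha|_Z$ has degree less than $c_Z$ in the
variables $u_a$.

\textup{(2)} $\int_X\Stab_o(\alpha)\Stab_{\overline o}(\alpha')
=\sum_Z(-1)^{c_Z}\int_Z\alpha\alpha'$.

\textup{(3)} If consecutive summands of $W$ are grouped together,
$\Stab_o$ is the composite of the maps $\Stab$ inside the groups and the
map $\Stab$ for the coarser decomposition.
\end{Proposition}

\begin{proof}
See \cite[\S\S3.3, 3.6, 3.7, 4.4]{MO}.
\end{proof}

\subsection{$R$-matrices}
Put $R_{o',o}=\Stab_{o'}^{-1}\Stab_o$. For two summands
$W=W^a\oplus W^b$ we write
\[
   R_{ab}(u)=\Stab_{(b,a)}^{-1}\Stab_{(a,b)},\qquad u=u_a-u_b .
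\]
This is a rational function of $u$ and preserves $\bv^a+\bv^b$. Its
expansion at $u=\infty$ begins with $1$, and the other coefficients are
endomorphisms of $H^*_T(X^A)$ divisible by $t$
\cite[\S\S3.7, 4.1]{MO}.

For a dimension vector $\bw'$ put
\begin{equation}\label{eq:phi}
  \phi_{\bw'}(u)=\prod_{k\in I}\prod_x
     \left(\frac{u-x-t}{u-x+t}\right)^{w'_k},
\end{equation}
where $x$ runs over the Chern roots of $V_k$.

\begin{Lemma}[cf.\ {\cite[\S4.7]{MO}}]\label{lem:vacuum}
Suppose that $\theta$ is positive, that $T_0$ acts trivially on $W^a$,
and that $u_b=0$. Let $p$ be the projection to the cohomology of the
component $Z_0=\{\bv^a=0\}$. Then
$\Stab_{(a,b)}\,p\,\Stab_{(b,a)}^{-1}$ is the multiplication by the
localized class which is $\phi_{\bw^a}(u)$ on $Z_0$ and zero on the other
components. The operator $pR_{ab}(u)p$ is the multiplication by
$\phi_{\bw^a}(u)$.
\end{Lemma}

\begin{proof}
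In the whole family $\widetilde X$, the attracting set of this component
is the closed subvariety $\{i|_{W^a}=0\}$. It is the total space of
$\Hom(V,W^a)$. So for a class $\alpha$ on $Z_0$, the restriction of
$\Stab_{(a,b)}\alpha$ is $\pm e(\Hom(W^a,V))\alpha$ on $Z_0$ and zero on
the other components. By Proposition~\ref{prop:Stab}(2),
$p\Stab_{(b,a)}^{-1}$ is the restriction to $Z_0$ divided by
$\pm e(\Hom(V,W^a))$. The ratio of these two classes is
\eqref{eq:phi}, the sign being fixed by the value $1$ at $u=\infty$.
\end{proof}

\subsection{Transfer matrices}
Let $z=(z_k)_{k\in I}$ be variables. Take an auxiliary framing of
dimension $\bw'$ with trivial $T_0$-action, and give it the label $*$.
The {\it transfer matrix\/} on $X=\M_\theta(\bv,\bw)$ is the partial
trace
\[
  \sT_{\bw'}(u)=\sum_{\bv'}z^{\bv'}
     \tr_{H^*_T(\M_\theta(\bv',\bw'))}R_{*,\bw}(u).
\]
Here $R_{*,\bw}$ is the $R$-matrix for the sum of the auxiliary framing
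and $W$.

\begin{Definition}[{\cite[\S6.5]{MO}}]
Let $\theta$ be positive. The {\it Baxter algebra\/} $\cB$ is the
$\bS[[z]]$-subalgebra of $\End_\bS(H^*_T(X))[[z]]$ generated by the
coefficients of $u^{-r}$ ($r\ge1$) in the series $t^{-1}\sT_{\bw'}(u)$.
\end{Definition}

The proof of Theorem~\ref{thm:Baxter} will show that one obtains the same
algebra whether one allows all $\bw'$ or only the coordinate vectors.

\section{Quantum cohomology}\label{sec:QH}

\subsection{Definition}
Put $\kappa=c_1(T^{1/2})$. For a curve class $\beta$ let
\[
   z^\beta=\prod_kz_k^{\langle c_1(V_k),\beta\rangle},\qquad
   q^\beta=(-1)^{\langle\kappa,\beta\rangle}z^\beta .
\]
This change of signs between the Novikov variables $q$ and the variables
$z$ is the one made in \cite{MO}. The quantum product is defined by
\[
  \int_X(x_1\star x_2)\,x_3=\sum_\beta q^\beta
   \int_{[\overline M_{0,3}(X,\beta)]^\vir}
   \ev_1^*x_1\,\ev_2^*x_2\,\ev_3^*x_3 .
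\]
A connected complete curve lies in a fiber of $\pi$. Hence the evaluation
maps are proper, and the structure constants are series in $z$ with
coefficients in $\bS$. For positive $\theta$ they are power series. In
general they belong to the field $\Lambda$ of series
$\sum_{\alpha\in\Z^I}f_\alpha z^\alpha$, $f_\alpha\in\bk$, which have
finitely many terms with $\theta\cdot\alpha$ below any given bound. This
field contains $\bk(z)$.

Since $1$ is the unit for $\star$, an operator $P$ which commutes with
all quantum multiplications is the quantum multiplication by $P(1)$. We
shall use this remark several times.

\begin{Proposition}\label{prop:reduced}
For $\beta\neq0$, the equivariant class
$[\overline M_{0,l}(X,\beta)]^\vir$ has complex dimension $2d-3+l$ and is
divisible by $t$.
\end{Proposition}

\begin{proof}
Up to a constant, the quotient is the reduced virtual class. See
\cite{BMO} and \cite[Chapter~7]{MO}.
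\end{proof}

\subsection{Seidel operators}
For a decomposition $W=W^a\oplus W^b$ put
\begin{equation}\label{eq:Seidel}
   \sS=\Stab_{(a,b)}\circ\, z^{\bv^a}\circ\Stab_{(b,a)}^{-1}.
\end{equation}

\begin{Proposition}\label{prop:Seidel}
The operator $\sS$ is a quantum multiplication in the localized
$T\times A$-equivariant cohomology of $X$.
\end{Proposition}

\begin{proof}
The cocharacter which scales $W^a$ is minuscule. By
\cite[Theorem~9.3.1]{MO}, its shift operator in the stable basis is the
quantum Knizhnik--Zamolodchikov operator, which is $z^{\bv^a}R_{ab}(u)$
composed with a translation of $u$. When the step of the translation is
set to zero, a shift operator becomes the quantum multiplication by the
Seidel element. See \cite{Se}, \cite[Chapter~8]{MO} and \cite[\S3]{Ir}.
\end{proof}

The next lemma is the usual calculation of the theory of integrable
lattice models.

\begin{Lemma}\label{lem:ST}
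The operator $\sS$ commutes with the transfer matrices on $X$.
\end{Lemma}

\begin{proof}
Write $g_a=z^{\bv^a}$ and $g_*=z^{\bv'}$. By
Proposition~\ref{prop:Stab}(3), a transfer matrix becomes
$\tr_*(g_*R_{*b}R_{*a})$ when transported by $\Stab_{(a,b)}$, and
$\tr_*(g_*R_{*a}R_{*b})$ when transported by $\Stab_{(b,a)}$. As
$g_*g_a$ commutes with $R_{*a}$, we have
\[
  g_a\tr_*(g_*R_{*a}R_{*b})=\tr_*(R_{*a}g_*R_{*b})\,g_a
   =\tr_*(g_*R_{*b}R_{*a})\,g_a .
\]
The second equality holds because the matrix entries of $R_{*a}$ and
$R_{*b}$ act on different tensor factors. Each power of $z$ receives
finitely many terms.
\end{proof}

\section{Convolution}\label{sec:conv}

\subsection{Flop and transposition}
Let $X'=\M_{\theta'}(\bv,\bw)$ for a second stability parameter. Since
$X'_s=X_s$ for $s\ne0$, we can specialize the diagonal. We get a cycle of
dimension $2d$ in $X'\times_{\M_0}X$, and hence a graded map
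\[
   F\colon H^*_{T\times A}(X)\to H^*_{T\times A}(X').
\]
This is the flop correspondence (cf.\ \cite[\S4.10]{MO}).

Now assume that $T_0$ is trivial. Choose bases of $V$ and of the $W^a$,
and define an involution of $\bM$ by
\[
   \tau(B_h,i,j)=({}^{\mathrm t}B_{\overline h},\,{}^{\mathrm t}j,\,
   {}^{\mathrm t}i).
\]
It transposes $\mu$, commutes with $\C^*$, and intertwines the action of
$g\in G_\bv\times A$ with that of ${}^{\mathrm t}g^{-1}$. So it induces
involutions of $\M_0$ and of $X_s$ for $s\ne0$, with
$\tau^*V_k=V_k^\vee$. On $X_s$ it inverts the action of $A$. It preserves
each $Z_s$, and restricts there to the involution defined in the same
way for the quiver variety $Z$.

The specialization of the graph of $\tau$ is a cycle of dimension $2d$ in
\[
   \{(x,y)\in X\times X\mid \pi(x)=\tau\pi(y)\}.
\]
It defines a graded endomorphism $\sigma$ of $H^*_{T\times A}(X)$, which
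is linear in $t$ and satisfies $\sigma u_a=-u_a\sigma$. We use the same
letters $F$ and $\sigma$ for the corresponding operators on $X^A$, and
for the operators obtained by forgetting $A$.

\subsection{Compatibility with stable envelopes}

\begin{Proposition}\label{prop:conv}
\textup{(1)} The map $F$ is bijective, $F(1)=1$, and
$F\Stab_o=\Stab_oF$.

\textup{(2)} The operator $\sigma$ on $H^*_T(X)$ is an involution and
preserves the pairing $\int_X$. For a class $\alpha$ on $Z$ we have
\[
   \sigma\Stab_o(\alpha)=(-1)^{c_Z}\Stab_{\overline o}(\sigma\alpha).
\]

\textup{(3)} The operator induced by $\sigma$ on $H^{2p}(X)$ is $(-1)^p$.
\end{Proposition}

\begin{proof}
For $s\ne0$, the assertions (1) and (2) correspond to evident identities
between cycles. Namely, the diagonal is the unit for convolution, the
graph of $\tau$ is symmetric and its square is the diagonal, and
$\tau\times\tau$ maps $\Attr_o(Z_s)$ onto $\Attr_{\overline o}(Z_s)$. The
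sign in (2) is \eqref{eq:sign}. Specialization commutes with convolution
\cite[2.7.23]{CG}. So the same identities hold for $s=0$, in the
nonequivariant homology of the supports.

We claim that each is an identity in the top degree. For those which do
not involve $\Stab$, this is \eqref{eq:Steinberg} with $N=0$. For the
others, the support lies in the closed set of pairs $(x,y)$, $y\in Z$,
such that $\pi(x)$ flows to $\pi(y)$, or to $\tau\pi(y)$. As $\pi$ is
proper, $x$ flows to some fixed component $Z'$. By \eqref{eq:Steinberg},
the pairs with given $Z'$ form a set of dimension at most
$c_{Z'}+d_{Z'}+d_Z=d+d_Z$. This is the dimension of our cycles, and the
claim follows. In the top degree equivariant and nonequivariant homology
agree, which proves (1) and (2).

The closure of the graph of $\tau$ in
$\widetilde X\times_\C\widetilde X$ acts on $H^*(\widetilde X)$. Under the
isomorphisms of Proposition~\ref{prop:known}(3), this action becomes
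$\sigma$ on $H^*(X)$ and $\tau^*$ on $H^*(X_1)$. The ring $H^*(X_1)$ is
generated by the Chern classes of the $V_k$, and $\tau^*$ multiplies
$c_p(V_k)$ by $(-1)^p$. This gives (3).
\end{proof}

\section{Positivity}\label{sec:pos}

In this section $T=\C^*$, and cohomology has real coefficients.

\subsection{A compactification}
Let $T$ act on $\C$ with weight one, and put
\[
  \overline X=\bigl((X\times\C)\setminus(\pi^{-1}(0)\times0)\bigr)/T,
  \qquad
  \overline\M_0=\bigl((\M_0\times\C)\setminus\{(0,0)\}\bigr)/T .
\]
Both are projective, and $\overline X$ has dimension $2d$, has only
quotient singularities, and contains $X$ as an open subset (cf.\
\cite[\S1]{HRV}). The map $\overline X\to\overline\M_0$ is semismall onto
its image, since $\pi\times\mathrm{id}$ is. Restriction gives a ring
homomorphism
\[
   \mathrm{res}\colon H^*_T(X)=H^*_T(X\times\C)\to H^*(\overline X).
\]
The class $\eta=\mathrm{res}(t)$ is the pull-back of an ample class on
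$\overline\M_0$.

\begin{Lemma}\label{lem:res}
The map $\mathrm{res}$ is bijective in degrees $\le2d$. For
$x\in H^{4d}_T(X)$ we have $\int_Xx=\int_{\overline X}\mathrm{res}(x)$.
\end{Lemma}

\begin{proof}
The set which we removed has complex codimension at least $d+1$. This
gives the first assertion.

The group $H^{4d}_T(X\setminus X^T)$ vanishes, since
$(X\setminus X^T)/S^1$ has real dimension $4d-1$. So $x$ is the
pushforward of a class $x'$ on $X^T$. The part of $X^T\times\C$ which
survives in $\overline X$ is $(X^T\times\C^*)/T=X^T$. Hence both
integrals are equal to the integral over $X^T$ of the nonequivariant
class underlying $x'$.
\end{proof}

\subsection{The form}
We recall the Hodge--Riemann relations in the form which we need.

\begin{Proposition}\label{prop:HR}
Let $Y$ be a projective variety of dimension $2d$ with quotient
singularities, and let $\eta$ be the pull-back of an ample class under a
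semismall morphism. For $p\le d$ let $P^p\subset H^{2p}(Y)$ be the kernel
of $\eta^{2d-2p+1}$, and assume that all classes in $H^{2p}(Y)$ have type
$(p,p)$. Then $H^{2p}(Y)=\bigoplus_{r\le p}\eta^{p-r}P^r$. For $p=d$ this
decomposition is orthogonal, and the intersection form is definite of
sign $(-1)^r$ on $\eta^{d-r}P^r$.
\end{Proposition}

\begin{proof}
For nonsingular $Y$ see \cite[Theorem~2.3.1]{dCM}. In general
$\Q_Y[2d]$ is the intersection complex, and its direct image under a
semismall morphism is perverse. Apply \cite[Th\'eor\`eme~5.3.1]{Sa} to
this morphism, and then to the map from its target to a point.
\end{proof}

By Proposition~\ref{prop:known}, $H^*_T(X)$ is free over $\R[t]$ with
generators in even degrees $\le2d$. So a basis of $H^{2d}_T(X)$ over
$\R$ is a basis of the localized cohomology.

\begin{Theorem}\label{thm:positive}
The form $\langle x,y\rangle=\int_Xx\cdot\sigma(y)$ on $H^{2d}_T(X)$ is
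symmetric and positive definite.
\end{Theorem}

\begin{proof}
Filter $H^{2d}_T(X)$ by the subspaces $U_p=t^{d-p}H^{2p}_T(X)$, so that
$U_p/U_{p-1}=H^{2p}(X)$. By Lemma~\ref{lem:res} and
Proposition~\ref{prop:known}(2), the groups $H^{2p}(\overline X)$ with
$p\le d$ are spanned by algebraic classes. So Proposition~\ref{prop:HR}
applies to $\overline X$. Under $\mathrm{res}$, the subspace $U_p$ becomes
$\bigoplus_{r\le p}\eta^{d-r}P^r$. It follows that $H^{2d}_T(X)$ is the
orthogonal direct sum, for $\int_X$, of the spaces
$U_p\cap U_{p-1}^\perp\cong U_p/U_{p-1}$, and that $\int_X$ is definite
of sign $(-1)^p$ on the $p$th of them.

The operator $\sigma$ preserves the filtration and the pairing $\int_X$.
Hence it preserves $U_p\cap U_{p-1}^\perp$, and acts there by $(-1)^p$ by
Proposition~\ref{prop:conv}(3). The two signs cancel.
\end{proof}

\begin{Example}
Let $X=T^*\mathbb P^1$. The classes $t$ and $[\mathbb P^1]$ are
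orthogonal for $\int_X$, with squares $1/2$ and $-2$. The operator
$\sigma$ is the reflection in $[\mathbb P^1]$.
\end{Example}

\subsection{Unitarity}
In the setting of \S\ref{subsec:fixed}, choose an orthonormal basis of
$H^{2d_Z}_T(Z)$ for each component $Z$. Then $R_{o',o}$ becomes a matrix
with entries in $\R(t,u)$, where $u=(u_0,\dots,u_N)$.

\begin{Corollary}\label{cor:unitary}
We have ${}^{\mathrm t}R_{o',o}(-u)\,R_{o',o}(u)=1$.
\end{Corollary}

\begin{proof}
By Propositions~\ref{prop:conv}(2) and \ref{prop:Stab}(2),
\[
   \int_X\Stab_o(\alpha)\cdot\sigma\Stab_o(\alpha')
   =\sum_Z\int_Z\alpha\cdot\sigma(\alpha')
\]
for every $o$. So $R_{o',o}$ preserves the right hand side. This form is
semilinear in $\alpha'$ for $u\mapsto-u$, and its matrix in our basis is
the identity.
\end{proof}

\section{Auxiliary framings}\label{sec:framing}

From now on we fix a nonempty $X=\M_\theta(\bv,\bw)$ and a torus $T$, and
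put $n=\dim_\bk H(X)$. We may assume $\bv\neq0$.

\subsection{Choice of the data}
Given $\bw^1,\dots,\bw^N$, put $\bw^0=\bw$ and
\[
   \widehat X=\M_\theta(\bv,\bw^0+\bw^1+\dots+\bw^N),\qquad
   \dim\widehat X=2\widehat d .
\]
We let $T_0$ act trivially on the new framings. The symbols $Z$, $c_Z$,
$N_Z$ now refer to the components of $\widehat X^A$. One of them is $X$,
namely the component with $\bv^0=\bv$.

Given distinct positive integers $m_1,\dots,m_N$, we specialize
\[
   u_0=0,\qquad u_a=m_a/\epsilon\quad(a\ge1),
\]
and expand in powers of $\epsilon$. Thus $1/\epsilon$ is the equivariant
parameter of a one parameter subgroup $A'$ of $A$. It has the same fixed
points as $A$.

\begin{Lemma}\label{lem:choice}
The data can be chosen so that the following hold.

\textup{(1)} For every $\theta$ and every $Z$ we have $c_Z\le c_X$.

\textup{(2)} For positive $\theta$, the classes
$\phi_{\bw^a}(m_a/\epsilon)$, $a\ge1$, generate $H(X)((\epsilon))$ as a
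$\bk((\epsilon))$-algebra for the cup product.
\end{Lemma}

\begin{proof}
Put $|\bv|=\sum v_k$. Call $\bw'$ {\it large\/} if all its entries are at
least $d+|\bv|^2$. If $\bw^1,\dots,\bw^N$ are large and $Z\ne X$, then
$d_Z\ge d$ by \eqref{eq:dim}. So (1) holds for any number of large
framings.

For (2), write
\[
  \log\phi_{\bw'}(u)=\sum_{k\in I}\sum_{r\ge1}w'_k\,p_{k,r}\,u^{-r},
  \qquad p_{k,r}=\frac1r\sum_x\bigl((x-t)^r-(x+t)^r\bigr).
\]
Here $p_{k,r}$ is $-2t\sum x^{r-1}$ plus a combination of lower power
sums. So the $p_{k,r}$ generate $H(X)$. A subalgebra of
$H(X)((\epsilon))$ is finite dimensional over $\bk((\epsilon))$, hence
closed, and so contains the logarithm of each of its elements of the form
$1+O(\epsilon)$. It is therefore enough to arrange that the span of the
$\log\phi_{\bw^a}(m_a/\epsilon)$ contains every $p_{k,r}$.

Suppose that the span for the data chosen so far misses some $p_{k,r}$.
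Take a $\bk((\epsilon))$-linear form $\ell$ which vanishes on the span
but not on $p_{k,r}$. Choose a large $\bw'$ with
$\ell(\sum_{k'}w'_{k'}p_{k',r})\ne0$. The valuation of $\ell$ is bounded
below on $H(X)$. Hence the coefficient of each power of $\epsilon$ in
$\ell(\log\phi_{\bw'}(m/\epsilon))$ is a polynomial in $1/m$, and not all
these polynomials are zero. So there is a new integer $m$ such that
adding $(\bw',m)$ to the data enlarges the span. This process terminates.
\end{proof}

We fix such data, and the ordering $o=(0,1,\dots,N)$. By means of
$\Stab_o$, operators on the localized cohomology of $\widehat X$ are
regarded as matrices acting on
\[
   H(\widehat X^A)=H(X)\oplus\bigoplus_{Z\ne X}H(Z).
\]

\subsection{Limit of Seidel operators and transfer matrices}
For $a\ge1$ let $K_a$ be the matrix of the Seidel operator
\eqref{eq:Seidel} attached to $W^a$ and the sum of the other framings. By
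Proposition~\ref{prop:Stab}(3),
\begin{equation}\label{eq:Ka}
   K_a=R_{o,(a,o')}\;z^{\bv^a}\,R_{(o',a),o},
\end{equation}
where $o'$ is any ordering of the other labels. By
Proposition~\ref{prop:Stab}(1), both $R$-matrices are $1+O(\epsilon)$. So
$K_a$ has entries in $\bk[z][[\epsilon]]$, and
\begin{equation}\label{eq:Kmod}
   K_a\equiv z^{\bv^a}\pmod\epsilon .
\end{equation}

A transfer matrix on $\widehat X$ has the matrix
\begin{equation}\label{eq:That}
  \widehat\sT_{\bw'}(u)=\tr_*\bigl(z^{\bv'}R_{*N}(u-u_N)\cdots
     R_{*1}(u-u_1)\,R_{*0}(u)\bigr).
\end{equation}
All $R$-matrices here except the last are $1+O(\epsilon)$. Hence
$\widehat\sT_{\bw'}(u)$ has no pole in $\epsilon$. Modulo $\epsilon$ it
preserves each $H(Z)$, and acts on $H(X)$ by $\sT_{\bw'}(u)$.

\subsection{Limit of the quantum product}
For $\gamma\in H(X)$ let $\widehat\gamma$ be the localized class on
$\widehat X$ whose restriction is $\gamma$ on $X$ and zero on the other
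components.

\begin{Proposition}\label{prop:limit}
The matrix of $\widehat\gamma\,\star$ has entries in
$\Lambda[[\epsilon]]$. Modulo $\epsilon$, it is $\gamma\,\star$ on $H(X)$
and zero on $H(Z)$ for $Z\ne X$.
\end{Proposition}

\begin{proof}
{\bf Step 1}. We apply the virtual localization formula \cite{GP} for
$A'$, and group the terms in the usual way (cf.\ \cite{FL}). A finite
cover of $A'$ acts on the domain of a fixed stable map with three marked
points. One irreducible component of the domain separates the three
points. It has at least three special points, so the action on it is
trivial. Let $C_0$ be the largest connected subcurve with trivial action
which contains this component. Then $C_0$ is a stable map to some $Z$.
The rest of the curve consists of branches, each attached to $C_0$ at one
node and carrying at most one marked point. At the node, the cotangent
line of the branch has nonzero weight.

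For $l=1,2$ and $\beta\ne0$, let $M_{l,\beta}$ be the union of those
components of $\overline M_{0,l}(\widehat X,\beta)^{A'}$ on which the
cotangent line at the last marked point has nonzero weight. Let $\psi'$
be the equivariant Chern class of this line. Let $[M_{l,\beta}]^\loc$ be
the virtual class divided by the Euler class of the virtual normal
bundle. We regard the evaluation maps as maps to $\widehat X^A$, and
write $(\ )_Z$ for the part of a class which lies on $Z$. The
contributions of the two kinds of branches are
\begin{align*}
  \mathbf t_Z(\psi)&=e(N_Z)\sum_\beta q^\beta
    \left(\ev_{1*}\frac{[M_{1,\beta}]^\loc}{-\psi'-\psi}\right)_{\!Z},\\
  L_Z(x;\psi)&=x|_Z+e(N_Z)\sum_\beta q^\beta
    \left(\ev_{2*}\frac{\ev_1^*x\cap[M_{2,\beta}]^\loc}{-\psi'-\psi}
    \right)_{\!Z},
\end{align*}
expanded in powers of $\psi$. Here $q^\beta$ is formed with the class
$\kappa$ of $\widehat X$. The localization formula says that
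$\int_{\widehat X}(x_1\star x_2)\,x_3$ is equal to
\begin{equation}\label{eq:graph}
  \sum_{Z,\beta,b}\frac{q^\beta}{b!}
  \int_{[\overline M_{0,3+b}(Z,\beta)]^\vir}
  \frac{\prod_{p\le3}\ev_p^*L_Z(x_p;\psi_p)\,
        \prod_{p>3}\ev_p^*\mathbf t_Z(\psi_p)}
       {e\bigl(R\Gamma(f^*N_Z)\bigr)},
\end{equation}
where $f$ is the universal map. Each power of $z$ receives finitely many
terms.

{\bf Step 2}. We estimate the branches. By Proposition~\ref{prop:reduced}
and the localization theorem for $A'$, we have
$[M_{l,\beta}]^\loc=t\,\xi$ with
$\xi\in H^T_*(M_{l,\beta})((\epsilon))$. No element of $\bS$ is inverted
here. The class $\xi$ is homogeneous of complex dimension
$2\widehat d-2+l$, if $\epsilon$ is given dimension $1$. So the
coefficient of $\epsilon^m\psi^r$ in $\xi/(-\psi'-\psi)$ has dimension
\[
    2\widehat d-1+l+r-m .
\]

For $l=1$, its pushforward to $Z$ vanishes unless this number is at most
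$2d_Z$, that is, unless $m\ge2c_Z+r$. In the case of equality it is a
multiple of the fundamental class. As $e(N_Z)$ is a constant times
$\epsilon^{-2c_Z}(1+O(\epsilon))$, we get
\begin{equation}\label{eq:tail}
   \mathbf t_Z(\psi)=\lambda_Z\cdot1+O(\epsilon)
   \qquad\text{for some }\lambda_Z\in\Lambda .
\end{equation}

For $l=2$, the map $\ev_1\times\ev_2$ is proper and takes values in the
union of the varieties $Z'\times_{\M_0}Z$, where $\M_0$ is now the affine
model of $\widehat X$. By \eqref{eq:Steinberg}, the pushforward to
$Z'\times_{\M_0}Z$ vanishes unless $m\ge c_Z+c_{Z'}+r+1$. Therefore
\begin{equation}\label{eq:leg}
   L_Z(x;\psi)=x|_Z+\sum_{Z'}\epsilon^{\,c_{Z'}-c_Z+1}\,
      D_{Z,Z'}(x|_{Z'}),
\end{equation}
where the operators $D_{Z,Z'}$ have no pole in $\epsilon$.

{\bf Step 3}. Take $x_1=\widehat\gamma$, $x_2=\Stab_o(\alpha_2)$ and
$x_3=\Stab_{\overline o}(\alpha_3)$ with
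$\alpha_2,\alpha_3\in H(\widehat X^A)$. Recall that $e_Z$ is a nonzero
constant times $\epsilon^{-c_Z}$. By \eqref{eq:leg},
Lemma~\ref{lem:choice}(1) and Proposition~\ref{prop:Stab}(1),
\[
  L_Z(x_1;\psi)=\delta_{Z,X}\,\gamma+O(\epsilon),\qquad
  L_Z(x_p;\psi)=e_Z\bigl(\alpha_p|_Z+O(\epsilon)\bigr)\quad(p=2,3).
\]
The bundle $N_Z$ is symplectic, so $R\Gamma(f^*N_Z)$ has virtual rank
$2c_Z$. The inverse of its Euler class is thus $O(\epsilon^{2c_Z})$. It
follows that \eqref{eq:graph} has no pole, and that the terms with
$Z\ne X$ vanish modulo $\epsilon$.

Let $Z=X$. The normal bundle is the sum of
$N'=\bigoplus_{a\ge1}\Hom(W^a,V)$ and its dual. Suppose that a summand of
$f^*N'$ has rank $\rho$, degree $\delta$ and $A'$-weight $y$. Together
with its dual, it contributes $y^{\rho+\delta}(-y)^{\rho-\delta}$ to the
leading term of the Euler class. Hence
\[
  e\bigl(R\Gamma(f^*N_X)\bigr)
  =(-1)^{c_X+\langle c_1(N'),\beta\rangle}\,e_X^2\,(1+O(\epsilon)).
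\]
The class $\kappa$ of $\widehat X$ restricts on $X$ to the sum of
$c_1(N')$ and the class $\kappa$ of $X$. So the sign depending on $\beta$
converts $q^\beta$ for $\widehat X$ into $q^\beta$ for $X$. Modulo
$\epsilon$ no class $\psi_p$ remains. By \eqref{eq:tail}, the terms with
$b>0$ then contain an insertion of $1$, and vanish by the fundamental
class axiom. We conclude that
\[
  \int_{\widehat X}\bigl(\widehat\gamma\star\Stab_o\alpha_2\bigr)
     \Stab_{\overline o}\alpha_3
  =(-1)^{c_X}\int_X\bigl(\gamma\star\alpha_2|_X\bigr)\,\alpha_3|_X
     +O(\epsilon).
\]
By Proposition~\ref{prop:Stab}(2), this is the assertion.
\end{proof}

\section{Simple spectrum}\label{sec:main}

\subsection{The limit algebra}
The matrices $K_a$ commute with each other by
Proposition~\ref{prop:Seidel}. Let $K=K_1\cdots K_N$, and let $\cO$ be
the local ring of $\bk[z]$ at $z=0$. By \eqref{eq:Kmod}, modulo
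$\epsilon$ the matrix $K$ is $1$ on $H(X)$ and the nonconstant monomial
$z^{\bv-\bv^0}$ on every other $H(Z)$. The elements $1-z^{\bv-\bv^0}$ are
units of $\cO$. So Hensel's lemma gives an idempotent
\[
   \mathbf e\in\cO[[\epsilon]][K]
\]
which is congruent modulo $\epsilon$ to the projection onto $H(X)$.

\begin{Definition}
Let $\widehat\cA$ be the $\bk(z)((\epsilon))$-span of the products of
$\mathbf e$ with monomials in $K_1,\dots,K_N$. Let $\cA$ be the set of
reductions modulo $\epsilon$ of those elements of $\widehat\cA$ which
have no pole in $\epsilon$.
\end{Definition}

Every element of $\widehat\cA$ is unchanged by multiplication by
$\mathbf e$ on either side. So $\cA$ is a commutative unital subalgebra
of $\End H(X)\otimes\bk(z)$. The elements without pole form a saturated
lattice in $\widehat\cA$, so
$\dim_{\bk(z)}\cA=\dim_{\bk(z)((\epsilon))}\widehat\cA$.

By \eqref{eq:Ka} and Proposition~\ref{prop:conv}(1), the flop $F$ of the
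fixed point sets intertwines the matrices $K_a$ for $\theta$ and
$\theta'$. It does not involve $\epsilon$ or $z$. Hence
\begin{equation}\label{eq:Aflop}
    \cA_{\theta'}=F\cA_\theta F^{-1}.
\end{equation}

\begin{Proposition}\label{prop:A}
The algebra $\cA$ is the $\bk(z)$-span of the operators $\gamma\,\star$
with $\gamma\in H(X)$.
\end{Proposition}

\begin{proof}
We first show that $\dim\cA\ge n$. By \eqref{eq:Aflop} we may take
$\theta$ positive. The entries of $\mathbf e$ and $K_a$ lie in
$\cO[[\epsilon]]$, so we can set $z=0$. By Lemma~\ref{lem:vacuum}, $K_a$
then becomes the cup product with a class which vanishes on the
components with $\bv^a\ne0$ and is $\phi_{\bw^a}(m_a/\epsilon)$ on $X$.
In particular, the image of $K|_{z=0}$ is the $n$-dimensional space of
localized classes supported on $X$. The idempotent $\mathbf e|_{z=0}$ has
rank $n$, and $K|_{z=0}$ is invertible on its image. So the two images
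are equal. By Lemma~\ref{lem:choice}(2), there are $n$ monomials in the
$K_a$ whose products with $\mathbf e$ are linearly independent at $z=0$.
They are then linearly independent in $\widehat\cA$.

By Proposition~\ref{prop:Seidel}, $\widehat\cA$ commutes with
$\widehat\gamma\,\star$. By Proposition~\ref{prop:limit}, $\cA$ commutes
with $\gamma\,\star$ for every $\gamma$. Thus each $P\in\cA$ is the
quantum multiplication by $P(1)$. The map $\cA\to H(X)\otimes\bk(z)$,
$P\mapsto P(1)$, is therefore injective, and it is bijective because
$\dim\cA\ge n$.
\end{proof}

\begin{Theorem}\label{thm:rational}
The structure constants of the quantum product on $H(X)$ are expansions
of rational functions of $z$. For any two stability parameters, the flop
$F$ is an isomorphism of the quantum cohomology rings over $\bk(z)$.
\end{Theorem}

\begin{proof}
The first assertion is contained in Proposition~\ref{prop:A}. The
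operator $\gamma\,\star$ is the only element of $\cA$ which sends $1$ to
$\gamma$. So the second follows from \eqref{eq:Aflop} and $F(1)=1$.
\end{proof}

\subsection{The conjecture of Maulik and Okounkov}

\begin{Theorem}\label{thm:Baxter}
Let $\theta$ be positive. Then
\[
   \cB=\{\gamma\,\star\mid\gamma\in H^*_T(X)[[z]]\}.
\]
\end{Theorem}

\begin{proof}
By Lemma~\ref{lem:ST}, the matrix \eqref{eq:That} commutes with the
$K_a$, and so with $\widehat\cA$. Reducing modulo $\epsilon$, we see that
$\sT_{\bw'}(u)$ commutes with $\cA$. By Proposition~\ref{prop:A}, every
$P\in\cB$ is the quantum multiplication by $P(1)\in H^*_T(X)[[z]]$.

It remains to show that $P\mapsto P(1)$ is surjective. By Nakayama's
lemma it suffices to do so at $z=0$. There $\sT_{\bw'}(u)$ is the cup
product with $\phi_{\bw'}(u)$, by Lemma~\ref{lem:vacuum}. Let $\bw'$ be
the $k$th coordinate vector. The coefficient of $u^{-r}$ in
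$t^{-1}\phi_{\bw'}(u)$ is $-2\sum x^{r-1}$ plus a polynomial in $t$ and
the lower power sums of the Chern roots of $V_k$. These coefficients
generate $H^*_T(X)$ by Proposition~\ref{prop:known}(2).
\end{proof}

\subsection{Semisimplicity}

\begin{Theorem}\label{thm:simple}
\textup{(1)} Let $T=\C^*$. Specialize $t$ to a nonzero number, and $z$ to
a point with all $|z_k|=1$ at which the structure constants are regular.
Then the quantum cohomology of $X$ is isomorphic to the ring $\C^n$.

\textup{(2)} For every $T$, the ring $(H(X)\otimes\bk(z),\star)$ is
semisimple. For positive $\theta$, the Baxter algebra is diagonalizable
with one dimensional joint eigenspaces over an algebraic closure of
$\Lambda$.
\end{Theorem}

\begin{proof}
(1) Here $\bk=\C(t)$. Extend complex conjugation to an involution of
$\bk(z)((\epsilon))$ by
\[
    t\mapsto t,\qquad z_k\mapsto z_k^{-1},\qquad
    \epsilon\mapsto-\epsilon .
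\]
Use the orthonormal bases of Corollary~\ref{cor:unitary}, and let
$P^\dagger$ be the conjugate transpose of a matrix $P$. By that corollary
and \eqref{eq:Ka}, we have $K_a^\dagger=K_a^{-1}$. The inverse of a
matrix is a polynomial in it, so the algebra generated by the $K_a$ over
$\bk(z)((\epsilon))$ is stable under $\dagger$. In particular $\mathbf e$
and $\mathbf e^\dagger$ are commuting idempotents. They are congruent
modulo $\epsilon$, and hence equal. Thus $\widehat\cA$ is stable under
$\dagger$, and so is $\cA$.

By homogeneity we may specialize $t$ to $1$. At the given point $z$, the
operation $\dagger$ specializes to the ordinary hermitian adjoint. For
$\gamma$ in our basis, $(\gamma\,\star)^\dagger$ is regular at this
point, and is the quantum multiplication by its value on $1$. So the
specialized operators of quantum multiplication form a commutative
algebra of dimension $n$ which is closed under adjoints. Its elements are
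normal matrices, and therefore it is isomorphic to $\C^n$.

(2) Take a basis of $H^*_T(X)$ over $\bS$. The discriminant of the trace
form of $\star$ is a series in $z$ with coefficients in $\bS$. If we set
the parameters of $T_0$ to zero, it becomes the discriminant for
$T=\C^*$, which is nonzero by (1). So the ring is semisimple. The last
assertion follows from Theorem~\ref{thm:Baxter}, since the cohomology is
the regular representation of this ring.
\end{proof}

\section{An example of type $E_8$}\label{sec:E8}

\subsection{The variety}
Let the graph be of type $E_8$, with simple Lie algebra $\mathfrak g$. In
Bourbaki's numbering we have
$\bigwedge^2\mathfrak g=\mathfrak g\oplus L(\varpi_7)$. The zero weight
space of $L(\varpi_7)$ therefore has dimension
$\binom82+120-8=140$.

Let $\bw$ be the seventh coordinate vector, let $\bv=\bC^{-1}\bw$, and
put $X=\M_\theta(\bv,\bw)$ with $\theta$ positive. Then
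$\dim X=(\varpi_7,\varpi_7)=6$. By \cite[10.2]{Na98}, the middle
cohomology of $X$ has the dimension of this zero weight space:
\begin{equation}\label{eq:140}
    \dim H^6(X)=140 .
\end{equation}
Since the graph is a tree and $\dim W=1$, every torus $T_0$ acts
trivially on $X$. So we lose nothing by taking $T=\C^*$.

\subsection{An automorphism}
We use the reflection functors of \cite{Maf,Na03}. For a vertex $k$ they
give a $\C^*$-equivariant isomorphism
\[
  \M_\theta(\bv,\bw)\cong\M_{s_k\theta}(\bv',\bw),\qquad
  \bw-\bC\bv'=s_k(\bw-\bC\bv).
\]
It leaves the bundles $V_l$ with $l\ne k$ unchanged. In nonequivariant
$K$-theory it replaces $V_k$ by $W_k+\sum_lV_l-V_k$, where $l$ runs over
the neighbors of $k$.

\begin{Theorem}\label{thm:E8}
The quantum cohomology $(H(X)\otimes\bk(z),\star)$ is not generated by
$H^2_T(X)$. The operators of quantum multiplication by divisors do not
have simple joint spectrum.
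\end{Theorem}

\begin{proof}
Since $\bw-\bC\bv=0$, the reflection functors do not change $\bv$. Let
$\alpha_k$ be the simple roots. For $p\ge1$, the functor at $k$
transforms the nonequivariant class $\sum_l\ch_p(V_l)\otimes\alpha_l$ by
$1\otimes s_k$. The longest element of the Weyl group is $-1$. So a
composite of reflection functors is an isomorphism
$\M_{-\theta}(\bv,\bw)\cong\M_\theta(\bv,\bw)$ which changes the sign of
every $\ch_p(V_l)$ with $p\ge1$. On the other hand, $\tau$ gives an
isomorphism $\M_\theta(\bv,\bw)\cong\M_{-\theta}(\bv,\bw)$ with
$\tau^*V_l=V_l^\vee$. Composing the two, we get a $\C^*$-equivariant
automorphism $\iota$ of $X$ such that
\[
    \iota^*\ch_p(V_l)=(-1)^{p+1}\ch_p(V_l)\quad\text{in }H^{2p}(X),
    \qquad p\ge1 .
\]

If all $\ch_2(V_l)$ were zero, then by Proposition~\ref{prop:known}(2)
the space $H^6(X)$ would be spanned by the $120$ cubic monomials in the
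$c_1(V_l)$ and the $8$ classes $\ch_3(V_l)$. This contradicts
\eqref{eq:140}. Hence $\iota^*$ is not the identity on $H^4(X)$.

The automorphism $\iota$ acts trivially on $H^2(X)$. For
$D\in H^2_T(X)$ we thus have $\iota^*D=D+ct$ with $c\in\C$. The
restrictions of $D$ to the points of $X^T$ form a nonempty finite set,
and $\iota^*D$ gives the same set. So $c=0$. As $\iota$ also preserves
$q^\beta$, the map $\iota^*$ is a nontrivial $\bk(z)$-algebra
automorphism of the quantum cohomology which fixes $H^2_T(X)$. This
proves the first assertion. Commuting operators with simple joint
spectrum generate their own commutant, so the second follows from the
first.
\end{proof}

\end{document}
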